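\documentclass[12pt]{article}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\comp}{\mathbb{C}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\MA}{{\rm MA}}
\newcommand{\alg}{{\rm alg}}

\title{Rigidity at the infinity of the space of positive metrics:\\
Tits boundaries, spectral measures and isometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent\textbf{Abstract.}
Test configurations of a polarized manifold define points on the Tits boundary of its space of positive metrics. We prove that, in dimension at least two, the closure of these points, viewed merely as a metric space, determines the manifold and the ray of its polarization up to an automorphism of the field $\comp$. We also find all the isometries of this space.

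We further prove that every isometry between the Mabuchi completions of two compact K\"ahler manifolds is induced by a biholomorphism or an anti-biholomorphism. This was known for differentiable isometries of the space of smooth metrics.

\tableofcontents

\section{Introduction}

This article studies how much of a complex manifold is remembered by the metric geometry of its space of positive metrics, and by the geometry at the infinity of that space.

For symmetric spaces, the answer is classical. The Tits boundary of the space of Hermitian norms of determinant one on $\comp^N$ is the building of flags. For $N\geq 3$, its isometries come from semilinear maps and from duality, by the fundamental theorem of projective geometry. The generalization of this fact by Tits \cite{Tits} lies behind Mostow's rigidity theorem in higher rank \cite{Mos}. Donaldson \cite{Don} proposed to regard the space of K\"ahler metrics as an infinite-dimensional symmetric space, and we establish the theorem of Tits in this setting.

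More precisely, let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n\geq1$. We endow the set of K\"ahler forms cohomologous to $\omega$ with the Mabuchi distance $d$, normalized by the volume. Its completion $\cE^2_0(X,\omega)$ is a ${\rm CAT}(0)$ space by Darvas \cite{D17}. Following Darvas-Lu \cite{DL}, the \textit{chordal distance} between geodesic rays $\ell,\eta$ departing from $\omega$ is
\begin{equation}
d(\ell,\eta):=\lim_{t\to\infty}\frac{d(\ell_t,\eta_t)}{t}.
\end{equation}
We denote by $\partial\cH(X,\omega)$ the set of rays of unit speed. The chordal distance on it equals $2\sin(\angle/2)$, where $\angle$ is the angle at infinity, so this is the Tits boundary, cf. \cite[\S II.9]{BH}.

Assume now that $[\omega]=c_1(L)$ for an ample line bundle $L$. Phong-Sturm \cite{PS} associated a geodesic ray with each ample test configuration of a power of $L$. We define the \textit{algebraic boundary} $\partial^{\alg}\cH(X,L)$ as the closure in $\partial\cH(X,\omega)$ of the directions of these rays. It depends only on the ray spanned by $c_1(L)$, see Section \ref{s_joint}.

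Finski \cite[Theorem 1.1]{Fin} proved that the chordal distance between two Phong-Sturm rays is the spectral distance between the corresponding filtrations of the section ring. The algebraic boundary is therefore a purely algebraic object. In particular, let $f:X\to Y$ be an isomorphism of \textit{abstract schemes}, i.e. a conjugation by an automorphism of $\comp$ followed by an isomorphism of complex varieties. For any polarization $M$ of $Y$, it induces an isometry from $\partial^{\alg}\cH(X,f^*M)$ to $\partial^{\alg}\cH(Y,M)$.

Our main result says that there are no other isometries. Here and below, an \textit{isometry} is a bijection preserving distances, and nothing else is assumed.

\begin{thm}\label{thm_tits}
Let $(X,L)$, $(Y,M)$ be polarized complex projective manifolds, $\dim X\geq 2$. Every isometry $\partial^{\alg}\cH(X,L)\to\partial^{\alg}\cH(Y,M)$ is induced by an isomorphism of abstract schemes $f:X\to Y$ such that $f^*M$ is numerically proportional to $L$.
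\end{thm}

\begin{rem}
a) The statement is sharp. For curves, any bijection $X(\comp)\to Y(\comp)$ induces an isometry, see Remark \ref{rem_curves}, as for symmetric spaces of rank one. Automorphisms of $\comp$ cannot be removed either: the conjugate manifolds of Serre \cite{Ser} have isometric algebraic boundaries and different fundamental groups.

b) By Trusiani \cite[Theorem A]{Tru}, the class $c_1(L)$ contains a K\"ahler metric of constant scalar curvature if and only if $(X,L)$ is ${\rm Aut}^{\circ}(X,L)$-uniformly K-stable. This condition is invariant under conjugation. Hence the existence of such a metric depends only on the isometry class of $\partial^{\alg}\cH(X,L)$.
\end{rem}

The geometry at the infinity also controls the interior, where neither projectivity nor a restriction on the dimension is needed.

\begin{thm}\label{thm_royden}
Let $(X,\omega)$, $(Y,\omega')$ be compact connected K\"ahler manifolds. Every isometry $\cE^2_0(X,\omega)\to\cE^2_0(Y,\omega')$ is given on currents either by $T\mapsto f^*T$ for a biholomorphism $f:Y\to X$, or by $T\mapsto -f^*T$ for an anti-biholomorphism $f:Y\to X$.
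\end{thm}

\begin{rem}
Lempert \cite{Lem} described smooth local isometries of spaces of K\"ahler potentials. Darvas \cite{D21} proved the conclusion of Theorem \ref{thm_royden} for differentiable isometries of the Fr\'echet manifold of smooth K\"ahler metrics. Their starting point is the differential of the map, which is not available here: a priori, an isometry need not send any smooth metric to a smooth one.
\end{rem}

Both theorems rest on the following one. To a pair of rays $\ell,\eta$ one can attach a probability measure $\pi_{\ell,\eta}$ on $\real^2$, their \textit{joint spectral measure}, see Proposition \ref{prop_joint}. The chordal distance is a single second moment of it.

\begin{thm}\label{thm_spec}
Let $F$ be an isometry between the Tits boundaries of two compact K\"ahler manifolds, or between the algebraic boundaries of two polarized manifolds. Then $\pi_{F\ell,F\eta}=\pi_{\ell,\eta}$ for all $\ell,\eta$.
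\end{thm}

Let us describe the proofs. For a symmetric space, the analogue of Theorem \ref{thm_spec} follows from the theory of maximal flats, and it holds only up to duality. We replace flats by a sequence of rays with logarithmic poles at more and more points. This sequence is asymptotically in general position with respect to \textit{every} ray, and it plays the role of an opposite Weyl chamber. Testing against it, we show that $F$ acts on the quantile functions of spectral measures through a single unitary operator of $L^2(0,1)$. By studying how rays branch, we then show that this operator is the identity.

Once spectral measures are preserved, so is the order. On the algebraic boundary, the order gives the Zariski topology, and we apply the reconstruction theorem of Koll\'ar-Lieblich-Olsson-Sawin \cite{KLOS}. In the interior, the order gives the sheaf of plurisubharmonic functions.

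We treat only the Mabuchi distance, and not its $L^p$ analogues. We also do not know whether an isometry of the full Tits boundary must preserve the algebraic boundary.

The paper has the following structure. In Section \ref{s_prel}, we recall the necessary pluripotential theory and construct $\pi_{\ell,\eta}$. In Section \ref{s_spec}, we prove Theorem \ref{thm_spec}, and in Section \ref{s_rec}, we deduce Theorems \ref{thm_tits} and \ref{thm_royden}.

\textbf{Notations.} We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$, $\omega_u=\omega+dd^cu$, $V=\int\omega^n$ and $\MA(u)=\omega_u^n/V$, where the product is non-pluripolar. The Lelong number of $\log|z|^2$ is $1$. We write $u\wedge v$ for the largest $\omega$-psh function below $u$ and $v$, or $-\infty$ if there is none. For $x\in\real$, we put $x_\pm=\max(\pm x,0)$.

We denote by $\HH$ the real Hilbert space of functions of mean zero in $L^2(0,1)$, with scalar product $(\cdot,\cdot)$. For $h\in\HH$, we let $(Rh)(s)=h(1-s)$, and $h^*$ is the nondecreasing rearrangement of $h$. Recall that $\|h^*-k^*\|$ is the least $L^2$-distance between random variables with the laws of $h$ and $k$, and that only the monotone coupling attains it.

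\section{Distances, singularities and geodesic rays}\label{s_prel}

In this section we express the chordal distance through the masses of singularities. Section \ref{s_energy} treats potentials, Section \ref{s_curves} recalls test curves, and Section \ref{s_joint} introduces the joint spectral measure.

\subsection{The Mabuchi distance and the energy}\label{s_energy}

We refer to \cite{D15,D17} for the finite energy spaces $(\cE^p,d_p)$ and their geodesics. We have $d_1\leq d_2=d$. Every element of $\cE^p$ is a decreasing limit of K\"ahler potentials, and decreasing limits in $\cE^p$ are $d_p$-limits. The Monge-Amp\`ere energy $E$, normalized by $E(0)=0$, is concave with differential $\MA$, and it is affine along geodesics. We identify $\cE^2_0$ with $\{E=0\}\subset\cE^2$.

Put $\Delta(u,v):=E(u)-E(u\wedge v)$. By \cite{D15},
\begin{equation}
d_1(u,v)=\Delta(u,v)+\Delta(v,u),\qquad d_1(u\wedge w,v\wedge w)\leq d_1(u,v).
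\end{equation}
So $\Delta$ is $d_1$-Lipschitz, increasing in $u$ and decreasing in $v$, and it vanishes exactly when $u\leq v$.

Let $u$ be a K\"ahler potential, $v$ a bounded potential, and $\xi$ the initial velocity of the geodesic from $u$ to $v$. By \cite[Lemma 4.5]{DLR},
\begin{equation}\label{eq_vel}
d_p(u,v)^p=\int|\xi|^p\,\MA(u).
\end{equation}
Replacing $v$ by $v+c$ replaces $\xi$ by $\xi+c$. Taking $p=1$, we get $\int\xi\,\MA(u)=E(v)-E(u)$ and
\begin{equation}\label{eq_delta}
\Delta(u,v+c)=\int(\xi+c)_-\,\MA(u),\qquad \Delta(v,u+c)=\int(\xi-c)_+\,\MA(u).
\end{equation}
Taking $p=2$, we get by density, for all $u,v\in\cE^2$,
\begin{equation}\label{eq_split}
d(u,v+c)^2=d(u,v)^2+2c(E(v)-E(u))+c^2.
\end{equation}
Thus $\cE^2=\cE^2_0\times\real$ isometrically.

\begin{lem}\label{lem_dist}
For $u,v\in\cE^2$, we have $d(u,v)^2=2\int_0^\infty\big(\Delta(u,v+c)+\Delta(v,u+c)\big)dc$.
\end{lem}
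\begin{proof}
For K\"ahler potentials, integrate (\ref{eq_delta}). In general, take K\"ahler potentials $u_j\downarrow u$, $v_j\downarrow v$, bounded above by $C$. Then $\Delta(u_j,v_j+c)\leq\Delta(C,v+c)$, which is integrable in $c$ by Fatou's lemma for the pairs $(C,v_j)$. The other term is similar, and dominated convergence applies.
\end{proof}

\subsection{Model potentials and test curves}\label{s_curves}

The \textit{mass} of an $\omega$-psh function is $m(u)=\int\MA(u)$, and we put $m(-\infty)=0$. It is increasing in $u$ by Witt Nystr\"om \cite{WN}. We call $\psi\leq0$ a \textit{model potential} if every $\omega$-psh $u\leq 0$ with $u\leq\psi+O(1)$ satisfies $u\leq\psi$.

We use two results of Darvas-Di Nezza-Lu. First, by \cite[Theorem 3.12]{DDL18}, for model potentials $\psi,\chi$,
\begin{equation}\label{eq_incl}
m(\psi\wedge\chi)=m(\psi)>0\quad\Longrightarrow\quad\psi\leq\chi.
\end{equation}
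Second, $m(u)+m(v)\leq m(u\wedge v)+m(\max(u,v))$, see \cite[\S 5]{DDLsing}. This includes the case $u\wedge v=-\infty$. Applied to $\chi\wedge w$ and $w'$, it gives
\begin{equation}\label{eq_diam}
0\leq m(\chi\wedge w)-m(\chi\wedge w')\leq m(w)-m(w')\qquad\text{whenever } w'\leq w.
\end{equation}

A \textit{test curve} is a decreasing concave family of model potentials $\psi_\tau$, $\tau<\tau^+$, tending to $0$ at $-\infty$, with $\int_{-\infty}^{\tau^+}(1-m(\psi_\tau))d\tau<\infty$. We put $\psi_\tau=-\infty$ for $\tau>\tau^+$. By Ross-Witt Nystr\"om \cite{RWN} and Darvas-Xia \cite[\S 3]{DX}, the Legendre transform
\begin{equation}
\hat\ell_\tau:=\inf_{t>0}(\ell_t-t\tau)
\end{equation}
is an order-preserving bijection from geodesic rays in $\cE^1$ departing from $0$ to test curves. Moreover,
\begin{equation}\label{eq_slope}
\sup_X\ell_t=t\tau^+_\ell,\qquad E(\ell_t)=t\int x\,d\mu_\ell(x),
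\end{equation}
where the \textit{spectral measure} $\mu_\ell$ is the probability measure with $\mu_\ell(]\tau,\infty[)=m(\hat\ell_\tau)$ for $\tau\neq\tau^+_\ell$. We call the potentials $\hat\ell_\tau$, $\tau<\tau^+_\ell$, the \textit{levels} of $\ell$. Their mass is a positive log-concave function of $\tau$, see \cite{DDLlog,DX}.

Hence $\mu_\ell$ can have an atom only at $\tau^+_\ell$. We write its mass as $1-s_\ell$. For $0<s<s_\ell$, there is exactly one level $\ell[s]$ of mass $1-s$. The quantile function $\ell^*$ of $\mu_\ell$ is continuous, strictly increasing on $]0,s_\ell[$ and constant on $]s_\ell,1[$. A ray is determined by $\ell^*$ and the chain $\ell[s]$.

Let $\cR$ be the cone of rays in $\cE^2$ departing from $0$, and $\cR_0$ the subcone of rays in $\cE^2_0$. For a polarized manifold, let $\cR^{\alg}\subset\cR$ be the closed cone generated by Phong-Sturm rays, and $\cR_0^{\alg}=\cR^{\alg}\cap\cR_0$.

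The \textit{profile} $\nu_u$ of a quasi-psh function $u$ is the function which assigns to a prime divisor over $X$ the generic Lelong number of $u$ along it. A potential $\psi$ is \textit{$\mathcal I$-model} if $\psi=\sup\{u\leq 0:\nu_u\geq\nu_\psi\}$. By \cite[Theorem 1.1]{DX}, the levels of a ray are $\mathcal I$-model if and only if it is a $d_1$-limit of Phong-Sturm rays. Such a ray is a decreasing limit of Phong-Sturm rays \cite[\S 6]{BBJ}, hence a $d_2$-limit if it lies in $\cR$, by \cite[Lemma 4.3]{DL}. So
\begin{equation}
\cR^{\alg}=\{\ell\in\cR:\text{ all levels of $\ell$ are $\mathcal I$-model}\}.
\end{equation}

\subsection{The joint spectral measure of two rays}\label{s_joint}

For filtrations, the measure below appears in Blum-Liu-Xu-Zhuang \cite{BLXZ}, and it refines the relative spectral measure of Chen-Maclean \cite{CM}. We need it for arbitrary rays, so we include a proof. The rooftop ray used in it is taken from Xia \cite{Xia}.

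\begin{prop}\label{prop_joint}
For $\ell,\eta\in\cR$, there is a probability measure $\pi_{\ell,\eta}$ on $\real^2$, with marginals $\mu_\ell,\mu_\eta$, such that for $\sigma\neq\tau_\ell^+$, $\tau\neq\tau^+_\eta$,
\begin{equation}\label{eq_joint}
\pi_{\ell,\eta}(x>\sigma,\,y>\tau)=m(\hat\ell_\sigma\wedge\hat\eta_\tau).
\end{equation}
Moreover, $d(\ell,\eta)^2=\int(x-y)^2d\pi_{\ell,\eta}$.
\end{prop}
\begin{proof}
By (\ref{eq_diam}), the right-hand side of (\ref{eq_joint}) has nonnegative mixed differences, is continuous in the stated range, and has the correct limits at $-\infty$. This gives $\pi_{\ell,\eta}$.

Let $\gamma^T_t$, $t\in[0,T]$, be the geodesic from $0$ to $\ell_T\wedge\eta_T$. By the comparison principle, $\gamma^T_t\leq\ell_t\wedge\eta_t$, so $\gamma^T_t$ decreases with $T$. Also $d_1(0,\gamma^T_t)\leq Ct$. Hence $\gamma^T$ converges to a ray $\gamma$, and $E(\gamma_1)=\lim E(\ell_T\wedge\eta_T)/T$. Clearly $\hat\gamma_\tau\leq\hat\ell_\tau\wedge\hat\eta_\tau$. Equality holds, since the subgeodesic $t\mapsto\hat\ell_\tau\wedge\hat\eta_\tau+t\tau$ lies below every $\gamma^T$.

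We apply this to $\ell_t$ and $\eta_t+ct$. By (\ref{eq_slope}),
\begin{equation}\label{eq_limdelta}
\lim_{t\to\infty}\frac{\Delta(\ell_t,\eta_t+ct)}{t}=\int\big(m(\hat\ell_\tau)-m(\hat\ell_\tau\wedge\hat\eta_{\tau-c})\big)d\tau=\int(x-y-c)_+\,d\pi_{\ell,\eta}.
\end{equation}
Since $E$ and the distance $d_1$ to the origin are linear along rays,
\[
\Delta(\ell_t,\eta_t+ct)\leq\Delta(t\tau^+_\ell,\eta_t+ct)=t\,\Delta(\tau^+_\ell,\eta_1+c).
\]
The last factor is integrable over $c>0$ by Lemma \ref{lem_dist}. That lemma and dominated convergence now give the formula for $d(\ell,\eta)$.
\end{proof}

In particular, multiplying test curves by $\lambda>0$ identifies the boundaries for $\omega$ and $\lambda\omega$ isometrically.

For $\ell,\eta\in\cR_0$, we have $\ell^*\in\HH$, and the speed $|\ell|$ equals $\|\ell^*\|$. We put
\begin{equation}
\langle\ell,\eta\rangle:=\tfrac12\big(|\ell|^2+|\eta|^2-d(\ell,\eta)^2\big)=\int xy\,d\pi_{\ell,\eta}.
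\end{equation}
This pairing is positively homogeneous in each variable. So an isometry of boundaries extends to a bijection of cones preserving $\langle\cdot,\cdot\rangle$.

We say that $\ell,\eta$ are \textit{aligned} if $\ell[s]=\eta[s]$ for all $s<\min(s_\ell,s_\eta)$. By (\ref{eq_incl}) and (\ref{eq_joint}), this means that $\pi_{\ell,\eta}$ is the monotone coupling of its marginals. Therefore
\begin{equation}\label{eq_align}
\langle\ell,\eta\rangle\leq(\ell^*,\eta^*),\quad\text{with equality if and only if $\ell,\eta$ are aligned.}
\end{equation}
If $\zeta$ is aligned with $\eta$ and $s_\zeta\leq s_\eta$, then $\zeta^*=\phi\circ\eta^*$ for a nondecreasing function $\phi$. By (\ref{eq_joint}),
\begin{equation}\label{eq_push}
\pi_{\ell,\zeta}=({\rm id}\times\phi)_*\pi_{\ell,\eta}\qquad\text{for all }\ell.
\end{equation}

Let $\cG$ be the cone of concave, nondecreasing, piecewise linear functions on $\real$ with finitely many pieces. For $g\in\cG$ nonconstant and $\eta\in\cR$, the family $\hat\eta_{g^{-1}(\tau)}$, $\tau<g(\tau^+_\eta)$, is again a test curve. Its ray lies in $\cR$, since it is bounded below by $\eta_{Ct}-C't$ for suitable constants. We subtract a multiple of $t$ to bring it into $\cR_0$, and denote the result by $g(\eta)$. For constant $g$, we put $g(\eta)=0$.

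The ray $g(\eta)$ is aligned with $\eta$, and it is algebraic if $\eta$ is. By (\ref{eq_push}), for $\ell\in\cR_0$,
\begin{equation}\label{eq_g}
\langle\ell,g(\eta)\rangle=\int x\,g(y)\,d\pi_{\ell,\eta}.
\end{equation}

\section{General position, branching and spectral measures}\label{s_spec}

This section is devoted to Theorem \ref{thm_spec}. Throughout, $\cC_X$ stands for $\cR_0$ or $\cR_0^{\alg}$, and $F:\cC_X\to\cC_Y$ is a bijection preserving $\langle\cdot,\cdot\rangle$. We do not assume that $\dim X=\dim Y$.

For $x\in X$ and $a\geq0$, let $W_x^a$ be the supremum of the nonpositive $\omega$-psh functions with Lelong number at least $a$ at $x$. For $a$ below a constant independent of $x$, it has the singularity $a\log|z-x|^2$ and mass $1-a^n/V$. Given finite sets $\Lambda_j\subset X$ and numbers $\epsilon_j>0$, we put
\begin{equation}
W_j(r):=\bigwedge_{x\in\Lambda_j}W_x^{\epsilon_j r_+},\qquad r\in\real.
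\end{equation}
This is the test curve of a ray $\eta_j\in\cR$, which is algebraic when $X$ is polarized. The following result is proved in Section \ref{s_free}.

\begin{prop}\label{prop_free}
One can choose $\Lambda_j,\epsilon_j$ so that $W_j(2)=-\infty$ for large $j$, and for every model potential $\psi$ and every $r\geq0$,
\begin{equation}\label{eq_free}
\lim_{j\to\infty}m(\psi\wedge W_j(r))=(m(\psi)-r^n)_+.
\end{equation}
\end{prop}

By (\ref{eq_joint}), this says that for any $\ell\in\cR_0$,
\begin{equation}\label{eq_opp}
\pi_{\ell,\eta_j}\longrightarrow\text{the law of }s\mapsto\big(\ell^*(1-s),\,s^{1/n}\big)\text{ on }]0,1[.
\end{equation}
The first marginal is fixed and the second has bounded support, so moments of order two converge as well. For $g\in\cG-\cG$, let $\tilde g\in\HH$ be the function $g(s^{1/n})$ minus its mean. These functions are dense in $\HH$, and $g(\eta_j)^*\to\tilde g$ for $g\in\cG$.

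From this, we deduce in Sections \ref{s_unit} and \ref{s_nest} the next two statements.

\begin{prop}\label{prop_unit}
There is a unitary operator $\Phi$ of $\HH$ with $(F\ell)^*=\Phi(\ell^*)$ for all $\ell\in\cC_X$. Moreover, $T:=\Phi R\Phi^{-1}$ preserves the law of every element of $\HH$.
\end{prop}

\begin{prop}\label{prop_id}
The operator $\Phi$ is the identity.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm_spec}]
By these propositions, $F$ preserves spectral measures. By (\ref{eq_align}), it preserves alignment. For $g\in\cG$, the rays $F(g(\eta))$ and $g(F\eta)$ have the same quantile function, and their chains are initial parts of the chain of $F\eta$. So they coincide. By (\ref{eq_push}), the functions $g_1(x)$, $g_2(y)$, for $g_1,g_2\in\cG$, then have the same covariance for $\pi_{\ell,\eta}$ and for $\pi_{F\ell,F\eta}$. These measures also have the same marginals, hence they are equal.
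\end{proof}

\subsection{Rays in general position}\label{s_free}

We prove here Proposition \ref{prop_free}. The idea is to place the poles on a fine periodic set whose Seshadri constants are almost maximal for all flat K\"ahler forms at once. The asymptotic maximality of Seshadri constants at many very general points is known, cf. K\"uchle \cite{Kuc}.

\begin{proof}[Proof of Proposition \ref{prop_free}]
\textit{Step 1: the sets $\Lambda_j$.} Fix a coordinate ball in $X$ containing the cube $Q=[0,1]^{2n}$, and let $\lambda$ be the Lebesgue measure. Let $\beta_1,\beta_2,\ldots$ be the constant positive $(1,1)$-forms whose class on $A=\comp^n/\mathbb Z[\sqrt{-1}]^n$ is rational. They are dense among all constant positive forms. Write $\beta_i^n=b_i\lambda$.

Let $S_j\subset A$ be a very general set of $j$ points. If $k\beta_i$ is very ample, $n$ general divisors of the corresponding linear system meet transversally in $k^nb_i$ points. The Seshadri constant of $\beta_i$ at these points is at least $1/k$. The same bound then holds at any subset of them, and at $S_j$ for $j\leq k^nb_i$. So we can choose $e_{ij}>0$, smaller than the Seshadri constant of $\beta_i$ at $S_j$, with
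\begin{equation}
\liminf_{j\to\infty}j^{1/n}e_{ij}\geq b_i^{1/n}.
\end{equation}

There is then a $\beta_i$-psh function on $A$, smooth outside $S_j$, with singularity $e_{ij}\log|z-x|^2$ at each $x\in S_j$. By a regularized maximum with a constant, we change it inside small disjoint balls $B_x$ into a smooth $\beta_i$-psh function $\gamma_{ij}$. We put
\begin{equation}
\Theta_{ij}:=(\beta_i+dd^c\gamma_{ij})^{n-1}=\beta_i^{n-1}+dd^c\sigma_{ij},
\end{equation}
where $\sigma_{ij}$ is smooth. For $n=1$, the last term is absent. Let $P$ be a closed positive $(1,1)$-current near $\overline{B_x}$, with Lelong number $a$ at $x$. By Stokes' formula and the comparison theorem for Lelong numbers \cite[\S III.7]{Dem},
\begin{equation}\label{eq_lelong}
\int_{B_x}P\wedge\Theta_{ij}\geq e_{ij}^{n-1}a.
\end{equation}

Choose integers $k_j\geq j$ with $k_j^{-2}\sup|\sigma_{ij}|\leq1/j$ for all $i\leq j$. Let $\Lambda_j$ be the set of $z\in[0,1[^{2n}$ such that $k_jz$ projects into $S_j$. It has $jk_j^{2n}$ points. We define $\epsilon_j$ by $\#\Lambda_j\cdot\epsilon_j^n=V$.

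\textit{Step 2: limits have large mass.} Suppose that $\omega$-psh functions $u_j$ have Lelong numbers at least $r\epsilon_j$ on $\Lambda_j$, and that $u_j\to u$ in $L^1$ along a subsequence. We claim that $m(u)\geq r^n$.

Fix $i$. Pull $\Theta_{ij}$ back by $z\mapsto k_jz$ and divide it by $k_j^{2n-2}$. The resulting positive form is $\beta_i^{n-1}+dd^c\sigma_j'$, with $\sup|\sigma'_j|\leq1/j$ for $j\geq i$. Let $\chi\geq0$ be a test function supported in the interior of $Q$. The masses of $\omega_{u_j}$ are bounded, so an integration by parts and (\ref{eq_lelong}) give
\begin{equation}
\int\chi\,\omega_{u_j}\wedge\beta_i^{n-1}\geq(e_{ij}k_j^{-2})^{n-1}\,r\epsilon_j\cdot jk_j^{2n}\Big(\int\chi\,d\lambda-o(1)\Big)-O(1/j).
\end{equation}
Since $\epsilon_j=(V/j)^{1/n}k_j^{-2}$, we obtain in the limit, by density of the $\beta_i$, that in the interior of $Q$,
\begin{equation}\label{eq_gav}
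\omega_u\wedge\beta^{n-1}\geq rV^{1/n}(\beta^n/\lambda)^{\frac{n-1}{n}}\lambda\qquad\text{for all constant }\beta>0.
\end{equation}

Write $\omega_u=dd^cv$. For a smooth psh function $v$, the inequalities (\ref{eq_gav}) are equivalent to $(dd^cv)^n\geq r^nV\lambda$, by the inequality of arithmetic and geometric means. They are stable under convolution and under maximum. Hence, for a fixed large $c$, the bounded functions $v_N=\max(v,c|z|^2-N)$ satisfy $(dd^cv_N)^n\geq r^nV\lambda$. Restricting to $\{v>c|z|^2-N\}$ and letting $N\to\infty$, we get $\MA(u)\geq r^n\lambda$ in the interior of $Q$. This proves the claim.

\textit{Step 3: conclusion.} Let $\psi$ be a model potential and $r^n>m(\psi)$. Then $\psi\wedge W_j(r)=-\infty$ for large $j$. Indeed, otherwise we normalize these functions to have supremum $0$. They remain below $\psi$, and a limit $u\leq\psi$ contradicts Step 2. In particular, $W_j(2)=-\infty$ for large $j$.

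Let $0\leq r\leq r'$, and let $j$ be large. We raise the Lelong numbers from $r\epsilon_j$ to $r'\epsilon_j$ one point at a time, applying (\ref{eq_diam}) with $w=W_x^{r\epsilon_j}$ and $w'=W_x^{r'\epsilon_j}$. This gives
\begin{equation}
m(\psi\wedge W_j(r))-m(\psi\wedge W_j(r'))\leq r'^{\,n}-r^n.
\end{equation}
The case $r=0$ gives the lower bound in (\ref{eq_free}). The upper bound follows by taking $r'^{\,n}$ slightly larger than $\max(m(\psi),r^n)$.
\end{proof}

\subsection{The action on quantile functions}\label{s_unit}

We now prove Proposition \ref{prop_unit}. The first step is to recognize from the metric when one ray is the sum of two others.

\begin{lem}\label{lem_add}
Let $\ell_1,\ell_2,\ell_3\in\cC_X$ satisfy $\langle\ell_3,\cdot\rangle=\langle\ell_1,\cdot\rangle+\langle\ell_2,\cdot\rangle$ on $\cC_X$. Then $\ell_3^*=\ell_1^*+\ell_2^*$, the three rays are pairwise aligned, and $s_{\ell_1},s_{\ell_2}\leq s_{\ell_3}$.
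\end{lem}
\begin{proof}
By (\ref{eq_g}) and (\ref{eq_opp}), $\langle\ell_i,g(\eta_j)\rangle\to(R\ell_i^*,\tilde g)$ for $g\in\cG$. This gives $\ell_3^*=\ell_1^*+\ell_2^*$, and then the inequalities between the $s_{\ell_i}$. Now
\[
|\ell_3|^2=\langle\ell_1,\ell_3\rangle+\langle\ell_2,\ell_3\rangle\leq(\ell_1^*,\ell_3^*)+(\ell_2^*,\ell_3^*)=|\ell_3|^2.
\]
By (\ref{eq_align}), $\ell_1$ and $\ell_2$ are aligned with $\ell_3$, and so with each other.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_unit}]
Fix $j$ and $g_1,g_2\in\cG$. Put $g_3=g_1+g_2$ and $\ell_i=F(g_i(\eta_j))$. By (\ref{eq_g}) and the surjectivity of $F$, Lemma \ref{lem_add} applies on $Y$ to $\ell_1,\ell_2,\ell_3$. So the map $g\mapsto F(g(\eta_j))^*$ is additive on $\cG$, and it extends to an additive map $U_j:\cG-\cG\to\HH$.

Let $g=g_1-g_2$ and $\ell\in\cC_X$. Write $\ell_i^*=\phi_i\circ\ell_3^*$ for $i=1,2$. By (\ref{eq_push}) and (\ref{eq_align}), the covariance matrix of $x,\phi_1(y),\phi_2(y)$ for the measure $\pi_{F\ell,\ell_3}$ is the matrix of pairings of $F\ell,\ell_1,\ell_2$. This is the matrix of pairings of $\ell,g_1(\eta_j),g_2(\eta_j)$, which is the covariance matrix of $x,g_1(y),g_2(y)$ for $\pi_{\ell,\eta_j}$. As $\phi_1(y)-\phi_2(y)$ has the law of $U_jg$, we deduce
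\[
\|U_jg\|^2={\rm Var}_{\mu_{\eta_j}}(g),\qquad\|(F\ell)^*-(U_jg)^*\|^2\leq{\rm Var}_{\pi_{\ell,\eta_j}}(x-g(y)).
\]
By (\ref{eq_opp}), for all $g\in\cG-\cG$,
\begin{equation}\label{eq_key}
\lim_j\|U_jg\|=\|\tilde g\|,\qquad\limsup_j\|(F\ell)^*-(U_jg)^*\|\leq\|R\ell^*-\tilde g\|.
\end{equation}

For two rays $\ell,\ell'$ and two functions $g,g'$, the triangle inequality now gives
\[
\|(F\ell)^*-(F\ell')^*\|\leq\|R\ell^*-\tilde g\|+\|\tilde g-\tilde g'\|+\|\tilde g'-R\ell'^*\|.
\]
Letting $\tilde g\to R\ell^*$ and $\tilde g'\to R\ell'^*$, we obtain $\|(F\ell)^*-(F\ell')^*\|\leq\|\ell^*-\ell'^*\|$. The same holds for $F^{-1}$. So $\ell^*\mapsto(F\ell)^*$ is a well-defined isometry, fixing $0$, between the sets of quantile functions of $X$ and $Y$. Both sets span dense subspaces of $\HH$, hence this map extends to a unitary operator $\Phi$.

We have $U_jg\to\Phi\tilde g$, so (\ref{eq_key}) reads $\|\Phi\ell^*-(\Phi\tilde g)^*\|\leq\|R\ell^*-\tilde g\|$. Letting $\tilde g\to R\ell^*$, we see that $\Phi R\ell^*$ has the law of $\Phi\ell^*$. By continuity, $Tw$ has the law of $w$ for every $w$ in the convex cone $K=\{\Phi\tilde g:g\in\cG\}$, which consists of nondecreasing functions.

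For $w_1,w_2\in K$, we have $\|Tw_1-Tw_2\|=\|w_1-w_2\|$. So $(Tw_1,Tw_2)$ is the monotone coupling, and $T(w_1-w_2)$ has the law of $w_1-w_2$. Since $K-K$ is dense, $T$ preserves all laws.
\end{proof}

\subsection{Branching of rays}\label{s_nest}

It remains to identify $\Phi$. For $s\in[0,1]$, let $\HH_s\subset\HH$ be the subspace of functions which are constant on $]s,1[$.

\begin{lem}\label{lem_nest}
For every $s\in]0,1[$, there is $\vartheta(s)\in]0,1[$ with $\Phi\HH_s=\HH_{\vartheta(s)}$.
\end{lem}
\begin{proof}
Let $\eta,\eta'\in\cC_X$ be two rays which are not aligned. Their \textit{branching point} is the largest $s$ such that $\eta[t]=\eta'[t]$ for all $t<s$. A ray $\zeta$ is aligned with both if and only if it is aligned with $\eta$ and $s_\zeta\leq s$. The quantile functions of these rays lie in $\HH_s$. They span a dense subspace of it, as one sees from the truncations $\min(\cdot,\tau)(\eta)$, $\tau<\eta^*(s)$.

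By (\ref{eq_align}) and Proposition \ref{prop_unit}, $F$ and $F^{-1}$ preserve alignment. Hence $\Phi\HH_s=\HH_{s'}$, where $s'$ is the branching point of $F\eta,F\eta'$. As $\HH_s$ is the closure of $\bigcup_{t<s}\HH_t$, it suffices to prove that branching points are dense in $]0,1[$.

Fix $0<a<b<1$. Take $\eta=\eta_i$ with $i$ so large that $s_\eta>b$, and put $\tau_0=\eta^*(a)$. Let $\eta'$ be the ray with test curve $\hat\eta_\tau\wedge W_j(\tau-\tau_0)$. This family is concave, since it is defined by lower bounds on Lelong numbers which are convex in $\tau$. Subtracting multiples of $t$ brings $\eta,\eta'$ into $\cC_X$ without changing their chains, and these chains agree up to $a$.

Choose $\tau_0<\tau_1<\tau_2$ close together, and let $\delta=(\tau_1-\tau_0)^n$. By (\ref{eq_free}), as $j\to\infty$,
\[
m(\hat\eta'_{\tau_1})\to m(\hat\eta_{\tau_1})-\delta>1-b,\qquad m(\hat\eta'_{\tau_1}\wedge\hat\eta_{\tau_2})\to m(\hat\eta_{\tau_2})-\delta.
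\]
For large $j$, the mass of $\hat\eta'_{\tau_1}\wedge\hat\eta_{\tau_2}$ is thus smaller than the masses of both $\hat\eta'_{\tau_1}$ and $\hat\eta_{\tau_2}$, so these levels are not comparable. Then $\hat\eta'_{\tau_1}$ is not a level of $\eta$, and the branching point lies in $[a,b]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_id}]
The operator $T$ is linear and preserves laws, so it preserves joint laws. Extended by $T1=1$, it is thus induced by an automorphism of the measure algebra of $]0,1[$.

Let $e_s=1_{]s,1[}-(1-s)$. Then $\HH_s\cap R\HH_{1-s}=\real e_s$. Applying $\Phi$, we see that
\[
\real\,\Phi e_s=\HH_{\vartheta(s)}\cap T\HH_{\vartheta(1-s)}.
\]
The right-hand side consists of the functions which are constant on $]\vartheta(s),1[$ and on a set of measure $1-\vartheta(1-s)$. Such a space is a line only if the two sets form a partition of $]0,1[$, up to null sets. Hence
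\[
\vartheta(s)+\vartheta(1-s)=1,\qquad\Phi e_s=c(s)\,e_{\vartheta(s)}\quad\text{for some }c(s)\neq0.
\]

The function $\vartheta$ is increasing, and $(e_s,e_t)=s(1-t)$ for $s\leq t$. So
\[
c(s)\vartheta(s)\cdot c(t)(1-\vartheta(t))=s(1-t),\qquad s\leq t.
\]
It follows that $c(s)\vartheta(s)=\alpha s$ and $c(s)(1-\vartheta(s))=\alpha^{-1}(1-s)$ for a constant $\alpha$. Since $\vartheta(1/2)=1/2$, we get $\alpha=\pm1$. Then $c=\alpha$, $\vartheta(s)=s$ and $\Phi=\pm{\rm id}$. The sign is positive, because $\Phi$ sends quantile functions to nondecreasing functions.
\end{proof}

\section{Reconstruction of the manifold}\label{s_rec}

In this section we derive the two rigidity theorems from Theorem \ref{thm_spec}. Section \ref{s_alg} deals with the algebraic boundary, and Sections \ref{s_order} and \ref{s_holo} with the interior. Using (\ref{eq_split}), we extend isometries from $\cE_0^2$ to $\cE^2$, and from $\cR_0$ to $\cR$, so that they commute with the addition of constants. On rays, they still preserve joint spectral measures.

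\subsection{The algebraic boundary and the Zariski topology}\label{s_alg}

We use the following case of the main theorem of Koll\'ar-Lieblich-Olsson-Sawin.

\begin{thm}[\cite{KLOS}]\label{thm_klos}
Let $X,Y$ be normal projective varieties over $\comp$, $\dim X\geq2$. Every homeomorphism $X\to Y$ for the Zariski topologies is induced by an isomorphism of abstract schemes.
\end{thm}

Let $\cP_X$ be the convex cone of profiles of all quasi-psh functions on $X$, ordered pointwise. It contains the profile $\nu_{\mathfrak a}$ of any nonzero ideal $\mathfrak a$, given by its orders of vanishing. For a subvariety or an effective divisor $Z$, we denote by $\nu_Z$ the profile of its ideal.

By Demailly's approximation theorem \cite{Dem92}, any $a\in\cP_X$ is the pointwise supremum of the profiles $\frac1k\nu_{\mathfrak a}\leq a$. If $a=\nu_u$, the set
\[
Z(a):=\{x\in X:a\geq c\,\nu_x\text{ for some }c>0\}
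\]
is the set where $u$ has positive Lelong number. By Siu's theorem, it is a countable union of proper subvarieties. It is nonempty if $a\neq0$. For a prime divisor $D\subset X$, we have $a(D)>0$ if and only if $D\subset Z(a)$, and $a-a(D)\nu_D\in\cP_X$.

\begin{proof}[Proof of Theorem \ref{thm_tits}]
Let $F$ be an isometry of algebraic boundaries.

\textit{Step 1: the action on profiles.} By Theorem \ref{thm_spec}, (\ref{eq_incl}) and (\ref{eq_joint}), the rule
\[
F_*\hat\ell_\tau:=\widehat{F\ell}_\tau,\qquad\tau<\tau^+_\ell,
\]
is a well-defined bijection between the sets of levels of algebraic rays on $X$ and $Y$. It preserves masses, it preserves the order in both directions, and it determines $F$.

For an $\omega$-psh function $\psi$ and $t\in[0,1]$, let $t\cdot\psi$ be the $\mathcal I$-model potential with profile $t\nu_\psi$. The family $t_+\cdot\psi$, $t<1$, is the test curve of an algebraic ray. Let now $\psi$ be a level. Then $t\mapsto F_*(t\cdot\psi)$ is concave, vanishes at $t=0$, and stays above $F_*\psi$. Hence $F_*(t\cdot\psi)\geq t\cdot F_*\psi$. The same inequality for $F^{-1}$ gives equality.

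Every element of $\cP_X$ has a positive multiple which is the profile of a level. So $F_*$ extends to a positively homogeneous isomorphism of ordered sets $F_*:\cP_X\to\cP_Y$.

\textit{Step 2: points.} Write $a\lesssim b$ if $a\leq Cb$ for some $C>0$. Any $a\neq0$ satisfies $\nu_x\lesssim a$ for some $x$. If also $a\lesssim\nu_{x'}$, then $x=x'$. So the minimal nonzero classes for $\lesssim$ are those of the profiles $\nu_x$. We obtain a bijection $f:X(\comp)\to Y(\comp)$ such that
\begin{equation}\label{eq_Z}
Z(F_*a)=f(Z(a)),\qquad a\in\cP_X.
\end{equation}

Let $Z\subsetneq X$ be an irreducible subvariety. By (\ref{eq_Z}) for $a=\nu_Z$, the set $f(Z)$ is a countable union of irreducible subvarieties $Z'_j$. Likewise, each $f^{-1}(Z_j')$ is a countable union of subvarieties. As $Z$ is not a countable union of proper subvarieties, it lies in some $f^{-1}(Z_j')$. So $f(Z)=Z'_j$. The same holds for $f^{-1}$, hence $f$ is a Zariski homeomorphism.

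By Theorem \ref{thm_klos}, $f$ is induced by an isomorphism of abstract schemes. The isometry associated with this isomorphism sends the deformation to the normal cone of $x$ to that of $f(x)$, so it induces the same map $f$ on points. Composing $F$ with its inverse, we may assume that $Y=X$ and $f={\rm id}$, with possibly different polarizations $L,M$.

\textit{Step 3: divisors.} Let $D\subset X$ be a prime divisor. By (\ref{eq_Z}), we have $F_*\nu_D=c\,\nu_D+r$, where $c>0$, $r\in\cP_X$ and $r(D)=0$. We claim that $r=0$.

For $\delta>0$, put $b_1=(c+\delta)\nu_D$ and $b_2=\frac{c+\delta}{\delta}\,r$. Then $F_*\nu_D$ is a convex combination of $b_1$ and $b_2$, so it lies below each of their common upper bounds. Hence $\nu_D\leq a_1+a_2$, where $a_i=F_*^{-1}b_i$. By (\ref{eq_Z}), $a_2(D)=0$. So $a_1(D)\geq1$, i.e. $a_1\geq\nu_D$, which means that $b_1\geq F_*\nu_D$. Letting $\delta\to0$ proves the claim. We write $F_*\nu_D=c_D\nu_D$.

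For small $t>0$, the level with profile $t\nu_D$ has mass $(L-tD)^n/L^n$. Therefore
\begin{equation}\label{eq_vol}
\frac{(L-tD)^n}{L^n}=\frac{(M-c_DtD)^n}{M^n}.
\end{equation}
Take a prime divisor $D\in|kL|$, and put $N=c_DL$. Comparing coefficients in (\ref{eq_vol}), we get $M^{n-1}N=M^{n-2}N^2=M^n$. By the Hodge index theorem, $M$ and $N$ are numerically equivalent. After rescaling the K\"ahler form, we may then assume that $M=L$. Now (\ref{eq_vol}) gives $c_D=1$ for every $D$.

\textit{Step 4: conclusion.} The profile of an effective divisor $\sum k_iD_i$ is the least upper bound in $\cP_X$ of the profiles $k_i\nu_{D_i}$. The profile of an ideal is the minimum of finitely many profiles of effective divisors. Any profile is a supremum of multiples of profiles of ideals. So $F_*$ fixes each of these in turn. Hence $F_*={\rm id}$ and $F={\rm id}$.
\end{proof}

\begin{rem}\label{rem_curves}
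On a curve, rescaled so that $V=1$, an $\mathcal I$-model potential is determined by its Lelong numbers $a(x)$. These are arbitrary, subject to $\sum a(x)\leq1$, and the mass is $1-\sum a(x)$. A family of such potentials is concave exactly when each $a(x)$ is convex in the parameter. By Proposition \ref{prop_joint}, the algebraic boundary thus depends only on the set $X(\comp)$.
\end{rem}

\subsection{Busemann functions and the order on potentials}\label{s_order}

We show here that an isometry of Mabuchi completions preserves the order. For a ray $\ell$ in $\cE^2$, with any origin, consider the Busemann cocycle
\begin{equation}
B_\ell(u,v):=\lim_{t\to\infty}\frac{d(u,\ell_t)^2-d(v,\ell_t)^2}{2t}.
\end{equation}
It is $|\ell|$-Lipschitz in each variable, and it depends only on the point at infinity and the speed of $\ell$, see \cite[\S II.8]{BH}.

We say that $\ell$ is \textit{negative} if $\Delta(\ell_t,0)=o(t)$. Since $\Delta$ is Lipschitz, this depends neither on the origin of the ray nor on the reference form. For $\ell\in\cR$, it means by (\ref{eq_limdelta}) that $\mu_\ell$ is supported in $]-\infty,0]$.

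\begin{prop}\label{prop_order}
For $u,v\in\cE^2$, we have $u\leq v$ if and only if $B_\ell(u,v)\leq0$ for all negative rays $\ell$.
\end{prop}

We need the following standard form of nonpositive curvature.

\begin{lem}\label{lem_exp}
Let $u$ be a K\"ahler potential and $w$ a bounded potential. Let $\xi,\xi'$ be the initial velocities of the geodesics from $0$ to $u$ and to $w$. Then $d(u,w)^2\geq\int(\xi-\xi')^2\,\MA(0)$.
\end{lem}
\begin{proof}
If $w_k\downarrow w$, the velocities decrease to $\xi'$. So we may assume that $w$ is a K\"ahler potential. The two geodesics $u_s,w_s$ are then of class $\mathcal C^1$ up to the boundary, by Chen \cite{Chen}.

By concavity of $E$, we have $\Delta(a,b+c)\geq\int(a-b-c)_+\MA(a)$. With Lemma \ref{lem_dist} and the convexity of the distance, this gives
\[
s^2d(u,w)^2\geq d(u_s,w_s)^2\geq\int(u_s-w_s)_+^2\,\MA(u_s)+\int(w_s-u_s)_+^2\,\MA(w_s).
\]
As $s\to0$, the quotient $(u_s-w_s)/s$ tends uniformly to the continuous function $\xi-\xi'$, and both measures tend weakly to $\MA(0)$.
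\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_order}]
Let $u\leq v$, and let $\ell\in\cR$ be negative. By continuity, we may assume that $u,v$ are bounded. By (\ref{eq_split}), replacing $\ell_t$ by $\ell_t-\delta t$ changes $B_\ell(u,v)$ by $\delta(E(u)-E(v))$, so we may also assume that $\tau^+_\ell<0$. Then $\ell_t\leq u\leq v$ for large $t$. By Lemma \ref{lem_dist}, $d(u,\ell_t)\leq d(v,\ell_t)$, hence $B_\ell(u,v)\leq0$.

Conversely, assume that $B_\ell(u,v)\leq0$ for all negative $\ell$. Take K\"ahler potentials $u',v'$ at distance at most $\delta$ from $u,v$. After changing the reference form, we have $v'=0$, and
\begin{equation}\label{eq_almost}
B_\ell(u',0)\leq2\delta|\ell|\qquad\text{for all negative }\ell.
\end{equation}
Let $\xi$ be the initial velocity of the geodesic from $0$ to $u'$, and put $\mu=\MA(0)$. For $a>0$, consider the open set $A=\{\xi>a\}$.

By Vitali's covering lemma, half of the measure of $A$ is covered by finitely many disjoint coordinate balls $B_i=\{|z|<\rho_i\}\subset A$, on which $\frac12dd^c|z|^2\leq\omega\leq2dd^c|z|^2$. The function $\varphi$, equal to
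\[
\frac{\rho_i^2}{2}\Big(\log\frac{|z|^2}{\rho_i^2}+1-\frac{|z|^2}{\rho_i^2}\Big)
\]
on $B_i$ and to $0$ elsewhere, is nonpositive and $\omega$-psh. Let $x_i$ be the center of $B_i$, and let $\ell$ be the negative ray with test curve
\[
\hat\ell_\tau=\bigwedge_iW_{x_i}^{(1+\tau)_+\rho_i^2/2},\qquad\tau<0.
\]
Then $\max(\varphi,-t)\leq\ell_t\leq0$. So the initial velocity $\dot\ell$ takes values in $[-1,0]$ and vanishes outside $A$. For $-1<\tau<0$, the level $\hat\ell_\tau$ has the singularities of $(1+\tau)\varphi$. By (\ref{eq_vel}) and (\ref{eq_slope}),
\[
\kappa:=-\int\dot\ell\,d\mu=\frac{1}{(n+1)V}\sum_i\Big(\frac{\rho_i^2}{2}\Big)^n\geq\frac{\mu(A)}{2(n+1)4^n},\qquad|\ell|^2=\int\dot\ell^2d\mu\leq\kappa.
\]

Lemma \ref{lem_exp} for $w=\ell_t$ gives $B_\ell(u',0)\geq-\int\xi\,\dot\ell\,d\mu\geq a\kappa$. By (\ref{eq_almost}), $a\kappa\leq2\delta\sqrt\kappa$. Hence $\mu(\xi>a)\leq C\delta^2/a^2$, where $C$ depends only on $n$. Integrating in $a$ and using (\ref{eq_delta}), we obtain
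\[
\Delta(u',v')=\int\xi_+\,d\mu\leq2\sqrt C\,\delta.
\]
Letting $\delta\to0$, we conclude that $\Delta(u,v)=0$, i.e. $u\leq v$.
\end{proof}

\subsection{From the order to the complex structure}\label{s_holo}

We finish with an argument of Banach-Stone type, in the spirit of the description of order isomorphisms of convex functions by Artstein-Avidan and Milman \cite{AM}. It uses the following standard representation of max-plus linear functionals.

\begin{lem}\label{lem_max}
Let $\lambda$ be a real-valued functional on the continuous $\omega$-psh functions, which commutes with finite maxima and with the addition of constants. Then there is $\phi:X\to\,]-\infty,+\infty]$ such that $\lambda(u)=\sup_X(u-\phi)$ for all $u$.
\end{lem}
\begin{proof}
Put $\phi=\sup_v(v-\lambda(v))$, so that $\lambda(u)\geq\sup(u-\phi)$. If $u<\phi+c$ everywhere, then by compactness $u\leq\max_i(v_i-\lambda(v_i))+c$ for finitely many $v_i$. As $\lambda$ is increasing, $\lambda(u)\leq c$.
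\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_royden}]
Let $F$ be an isometry. It induces an isometry of Tits boundaries, which preserves negative rays by Theorem \ref{thm_spec}. By Proposition \ref{prop_order}, $F$ and $F^{-1}$ preserve the order, hence finite maxima.

A potential $u\in\cE^2$ is continuous if and only if every decreasing sequence $u_j\to u$ in $\cE^2$ eventually satisfies $u_j\leq u+\delta$, for each $\delta>0$. This follows from Dini's theorem in one direction, and from smooth approximation in the other. So $F$ is a bijection between continuous potentials. From now on, all potentials are continuous.

\textit{Step 1: the map on points.} Fix $y\in Y$. By Lemma \ref{lem_max} for $u\mapsto Fu(y)$, there are $x\in X$ and $C$ such that $u(x)\leq Fu(y)+C$ for all $u$. By the same lemma for $v\mapsto F^{-1}v(x)$, we have $u(x)=\sup_Y(Fu-\phi)$ for some $\phi$. If $\phi(y')<\infty$, then $v(y')-v(y)$ is bounded above over all continuous $\omega'$-psh functions $v$. This forces $y'=y$, as one sees by truncating a logarithmic pole at $y$. Hence $u(x)=Fu(y)-\phi(y)$.

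The point $x=:f(y)$ is unique, and by symmetry $f:Y\to X$ is a bijection. With $h=F(0)$, we have
\begin{equation}\label{eq_form}
Fu=u\circ f+h.
\end{equation}
Small multiples of smooth functions are $\omega$-psh, so $f$ is continuous, and hence a homeomorphism.

\textit{Step 2: holomorphicity.} Let $q$ be a continuous $\omega$-psh function near a point $x$. Let $G$ be an $\omega$-psh function on $X$ with a logarithmic pole at $x$, continuous elsewhere. For large $C$, the function $\max(q-C,G)$ extends by $G$ to a global potential, which equals $q-C$ near $x$. So by (\ref{eq_form}),
\begin{equation}\label{eq_local}
q\circ f+h\ \text{ is $\omega'$-psh for every local continuous $\omega$-psh function }q.
\end{equation}

Apply this to $q=Np$, where $p$ is pluriharmonic, divide by $N$ and let $N\to\infty$. We see that $p\circ f$ is psh. Replacing $p$ by $-p$, we see that it is pluriharmonic. Hence $f$ is smooth, and so is $f^{-1}$.

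For a linear function $l$ of local coordinates on $X$, both $l\circ f$ and $(l\circ f)^2$ are annihilated by $\partial\bar\partial$. So $\partial(l\circ f)\wedge\bar\partial(l\circ f)=0$, and at each point one of the two factors vanishes. A vector space is not a union of two proper subspaces, so at each point either $\partial f=0$ or $\bar\partial f=0$. These two closed conditions exclude each other, since $f$ is a diffeomorphism. As $Y$ is connected, $f$ is holomorphic or anti-holomorphic. We let $\pm$ be the corresponding sign.

\textit{Step 3: the K\"ahler classes.} Apply (\ref{eq_local}) to $q=-\rho$, where $\rho$ is a local potential of $\omega$. This gives $\omega'+dd^ch\geq\pm f^*\omega$. The same argument for $F^{-1}$ gives the opposite inequality. By (\ref{eq_form}), we conclude that $\omega'+dd^c(Fu)=\pm f^*\omega_u$ for all continuous potentials $u$, and then for all $u\in\cE^2$ by density.
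\end{proof}

\end{document}
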